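\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newenvironment{romanlist}{\begin{enumerate}[label={\rm(\roman*)}]}{\end{enumerate}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{subsection}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\rk}{rk}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
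\newcommand{\cS}{{\mathcal S}}
\newcommand{\oo}{{\mathfrak o}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\mm}{{\mathfrak m}}

\begin{document}
\title{Stacks with quasiprojective coarse space are quotient stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

We prove that an algebraic stack with finite diagonal and quasiprojective
coarse moduli space admits a finite flat cover by a scheme.
It follows that such a stack has the resolution property and is the
quotient of a quasi-affine scheme by a general linear group.
The singularities are arbitrary, the stabilizers may be wild or
nonreduced, and the base may be any noetherian ring.
Edidin, Hassett, Kresch and Vistoli \cite{ehkv} asked whether every
separated Deligne-Mumford stack is a quotient stack.
The answer is thus affirmative whenever the coarse space is
quasiprojective. We do not treat other coarse spaces.

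A stack with a finite flat cover by a scheme is a quotient stack, and a
reduced stack with finite diagonal has such a cover over a dense open
substack \cite{kcycle,ehkv}.
The difficulty is to produce vector bundles on the whole stack.
For $\mu_n$-gerbes over a quasiprojective scheme, this is Gabber's theorem
that torsion Brauer classes come from Azumaya algebras \cite{gab,dj}.
On a smooth Deligne-Mumford stack with trivial generic stabilizer, jet
bundles suffice \cite{ehkv}.
Kresch and Vistoli \cite{kv} combined these two facts to treat smooth,
generically tame Deligne-Mumford stacks over a field with quasiprojective
coarse space, and Bragg, Hall and Mathur \cite{bhm} removed the tameness
hypothesis.
Mathur \cite{mat} treated normal separated tame stacks of dimension two.
A singular stack has no jet bundles and need not be a gerbe over a stack
with trivial generic stabilizer.
As far as we know, the singular case has been open even for
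Deligne-Mumford stacks over the complex numbers with affine coarse space.
For this reason, being a quotient stack appears as a separate hypothesis
in the study of Quot schemes \cite{os} and in the definition of a
projective stack \cite{kgeom}.

We look for a vector bundle whose fiber at every point is a multiple of
the regular representation of the stabilizer, and we call such a bundle
{\em regular}.
These are the bundles that L\"uck and Oliver \cite{lo} and Pardon
\cite{par} construct in topology.
They have two useful features in our setting (section \ref{local}).
Over an affine part of the coarse space they are projective objects, even
when the stabilizers are wild.
And a regular bundle is determined by its rank, Zariski locally on the
coarse space.
In particular it absorbs other bundles: $E\otimes F$ is locally a direct
sum of copies of $E$.

Absorption allows us to carry the proof of Gabber's theorem over from
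gerbes to all stacks with finite diagonal.
Over an affine base, the rational Grothendieck ring of regular bundles has
exactly one idempotent of rank one.
Bundles which represent multiples of this idempotent can therefore be
glued (section \ref{affine}); the patching is modeled on the arguments of
Gabber \cite{gab} and Hoobler \cite{hoo} for Azumaya algebras.
Over a quasiprojective base we extend local bundles to coherent sheaves
and shrink the locus where they fail to be locally free
(section \ref{enlarge}).
Here we use de Jong's device \cite{dj} of taking the kernel of a general
map from a direct sum to a tensor product.
It applies because a tensor product of two of our sheaves still absorbs
vector bundles wherever one of the factors is regular.
A regular bundle yields a finite flat cover by the slicing method of
\cite{kv} (section \ref{covers}).
The passage to a general base and some applications are in
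section \ref{general}.

\section{Regular bundles}
\label{regular}

\subsection{Definition and main result}

\begin{conv}
Algebraic stacks are as in \cite{sp}.
A morphism $\pi\colon X\to Y$ from an algebraic stack to a scheme is
{\em quasi-finite} if it is of finite type, has quasi-finite diagonal, and
has finitely many points in each geometric fiber.
All our stacks are separated and quasi-finite over a scheme $Y$, so they
have finite diagonal over $Y$.
Subscripts denote base change on $Y$.
A {\em vector bundle} is a locally free sheaf of finite rank.
A {\em finite flat cover} of $X$ is a finite locally free morphism
$Z\to X$ of constant positive degree such that $Z$ is a scheme.
\end{conv}

Let $K$ be algebraically closed.
A geometric point $x\colon\Spec K\to X$ has a stabilizer $G_x$, which is a
finite group scheme over $K$.
The morphism $BG_x\to X_K$ is a proper monomorphism, hence a closed
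immersion, and $(X_K)_{\rm red}$ is a finite disjoint union of such
substacks.

Let $G$ be a finite group scheme over $K$, of order $|G|$.
Its representations are the modules over the group algebra $KG$, the dual
of the coordinate ring of $G$.
We call a representation {\em free} if it is a free $KG$-module.
The coordinate ring of $G$ is free of rank one, the dual of a
finite-dimensional free representation is free, and the tensor product of a
free representation with any representation is free
\cite[I.3 and I.8]{jan}.

\begin{defn}
A vector bundle $E$ on $X$ is {\em regular} if it has constant positive
rank and $x^*E$ is a free representation of $G_x$ for every geometric
point $x$.
\end{defn}

We agree that the empty stack has a finite flat cover and regular bundles
of all ranks.
Our goal is the following theorem.

\begin{thm}
\label{mainthm}
Let $Y$ be a quasi-compact scheme with an ample invertible sheaf $L$.
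Let $X$ be an algebraic stack and let $\pi\colon X\to Y$ be separated,
quasi-finite, and of finite presentation.
\begin{romanlist}
\item There is a finite flat cover $q\colon Z\to X$ which is a local
complete intersection morphism, with $Z$ quasi-affine over $Y$.
\item The bundle $E=q_*\cO_Z$ is regular.
\item Every quasi-coherent sheaf on $X$ is a quotient of a direct sum of
bundles $E\otimes\pi^*L^{-i}$. In particular, $X$ has the resolution
property.
\item We have $X\simeq[W/GL_N]$ for some $N$ and some quasi-affine
scheme $W$.
\end{romanlist}
\end{thm}

\begin{rem}
\label{keelmori}
Let $X$ be of finite type and with finite diagonal over a noetherian
scheme.
By the Keel-Mori theorem \cite{km,con}, it has a coarse moduli space $Y$,
separated and of finite type over the base, and $X\to Y$ is proper and
quasi-finite.
So Theorem \ref{mainthm} applies when the base is affine and $Y$ is
quasiprojective.
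We do not insist that $Y$ be the coarse space, because we want hypotheses
that are stable under base change.
\end{rem}

\subsection{Operations on regular bundles}

\begin{lm}
\label{ops}
\begin{romanlist}
\item Regular bundles are preserved by direct sum, dual, base change on
$Y$, and tensor product with any vector bundle of constant positive rank.
\item The kernel of a surjection between regular bundles of different
ranks is regular.
\item If $q\colon Z\to X$ is a finite flat cover, then $q_*\cO_Z$ is
regular.
\item If $Y'\to Y$ is finite locally free of constant positive degree,
then the pushforward to $X$ of a regular bundle on $X_{Y'}$ is regular.
\end{romanlist}
\end{lm}

\begin{proof}
Part (i) follows from the facts recalled above, since base change on $Y$
does not alter stabilizers.
A surjection of finitely generated free $KG$-modules splits, and its
kernel is free by the Krull-Schmidt theorem. This gives (ii).

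For the rest, fix a geometric point $x$, put $G=G_x$, and recall that
pushforward along an affine morphism commutes with base change.
In (iii), $Z\times_XBG$ is an algebraic space which is finite over $BG$,
so it is a finite $K$-scheme.
Its structure sheaf is a successive extension of structure sheaves of
$K$-points.
Each of these pushes forward to the coordinate ring of $G$, and an
extension of free modules is free.
In (iv), $X_{Y'}\times_XBG=BG\times_K\Spec C$ for a finite $K$-algebra $C$.
A composition series of $C$ filters the fiber of the pushforward.
The graded pieces are fibers of the given bundle, so they are free.
\end{proof}

\subsection{Local properties}
\label{local}

\begin{conv}
From here to the end of section \ref{qproj}, $Y$ is noetherian and
$\pi\colon X\to Y$ is proper and quasi-finite.
\end{conv}

The next lemma is well known; cf.\ \cite{km,con}.

\begin{lm}
\label{localcover}
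If $Y$ is the spectrum of a henselian local ring, then $X$ has a finite
flat cover.
In general, $X$ has a finite flat cover \'etale locally on $Y$.
\end{lm}

\begin{proof}
Let $Y$ be henselian local.
Since $X$ has quasi-finite diagonal, there is a quasi-finite flat
surjection $U\to X$ with $U$ an affine scheme \cite[Tag 06MF]{sp}.
Then $U$ is quasi-finite over $Y$, so $U=Z\amalg U'$ with $Z$ finite over
$Y$ and $U'$ having empty closed fiber.
The flat morphism $Z\to X$ is finite, because $X$ has finite diagonal.
Its image is open and contains the closed fiber, so it is all of $X$,
as $\pi$ is proper.
Taking copies of $Z$ over the connected components of $X$, we make the
degree constant.
The second assertion follows by spreading out from the strict
henselizations of $Y$.
\end{proof}

The source of a finite flat cover $q\colon Z\to X$ is proper and
quasi-finite over $Y$, hence finite over $Y$.
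A quasi-coherent sheaf $M$ embeds in $q_*q^*M$.
Since $\pi_*$ commutes with flat base change, Lemma \ref{localcover} shows
that $\pi_*$ preserves coherence.

\begin{pr}
\label{localprop}
Let $E$ be a regular bundle on $X$.
\begin{romanlist}
\item The functor $\pi_*\sHom(E,-)$ is exact and faithful on $\QCoh(X)$.
\item If $Y=\Spec R$, then $\Lambda=\End(E)$ is a finite $R$-algebra and
$\Hom(E,-)$ is an equivalence from $\QCoh(X)$ to right $\Lambda$-modules.
It takes regular bundles to finitely generated projective modules.
\item For every geometric point $x\colon\Spec K\to X$, the map
$(\pi_*E)\otimes_{\cO_Y}K\to(x^*E)^{G_x}$ is surjective.
\item If $E'$ is regular and $\rk E'=\rk E$, then every point of $Y$ has a
Zariski neighborhood $U$ such that $E\simeq E'$ on $X_U$.
\end{romanlist}
\end{pr}

\begin{proof}
Fix $y\in Y$.
Choose a flat local homomorphism $\cO_{Y,y}\to A$, with $A$ a complete
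noetherian local ring whose residue field $\Omega$ is algebraically closed
\cite[$0_{\rm III}$, 10.3.1]{ega}.
We claim:
\begin{itemize}
\item[$(*)$] if $P$ and $F$ are regular bundles of the same rank on $X_A$,
and $P$ is a projective object of $\QCoh(X_A)$, then $P\simeq F$.
\end{itemize}
Indeed, $P$ and $F$ are isomorphic on the closed substack
$(X_\Omega)_{\rm red}$, by the definition of regularity.
By projectivity this isomorphism lifts to a map $P\to F$.
The support of the cokernel is closed and misses the closed fiber, so it
is empty. A surjection of bundles of equal rank is an isomorphism.

Let $q\colon Z\to X_A$ be a finite flat cover, of degree $m$, and let
$P=(q_*\cO_Z)^\vee$. This bundle is regular, and
$$\Hom(P,M)=\Gamma(Z,q^*M).$$
As $Z$ is affine and $q$ is faithfully flat, $P$ is a projective generator
of $\QCoh(X_A)$.
By $(*)$ we have $E_A^{\oplus m}\simeq P^{\oplus\rk E}$, so $E_A$ is a
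projective generator as well.
Since $y$ was arbitrary, (i) follows by flat base change.

Suppose $Y$ is affine.
By (i), $E$ is a projective generator, and $\Hom(E,-)$ commutes with
direct sums. Morita theory gives the equivalence in (ii).
Every regular bundle is projective by (i), and the finiteness assertions
hold because $\pi_*$ preserves coherence.

For (iii) we may assume $Y=\Spec R$.
By (i) for $E^\vee$, the functor $\Gamma(X,E\otimes-)$ is exact, and it
commutes with direct sums.
A free presentation of the $R$-module $K$ then gives
$\Gamma(X,E)\otimes_RK=\Gamma(X_K,E_K)$.
Now apply the same functor to the pushforward of the surjection
$\cO_{X_K}\to\cO_{BG_x}$ along the affine morphism $X_K\to X$.

For (iv) it is enough to treat $Y=\Spec\cO_{Y,y}$.
Let $Q=\Hom(E,E')$, a finitely generated projective $\Lambda$-module.
By $(*)$ we have $E_A\simeq E'_A$, so that
$Q\otimes A\simeq\Lambda\otimes A$ and hence
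$Q\otimes\Omega\simeq\Lambda\otimes\Omega$.
The Noether-Deuring theorem gives
$Q\otimes k(y)\simeq\Lambda\otimes k(y)$.
This isomorphism lifts to $Q\simeq\Lambda$ by projectivity and Nakayama's
lemma, and so $E'\simeq E$.
\end{proof}

\begin{cor}
\label{absorb}
Let $E$ be a regular bundle, $F$ a vector bundle of rank $r>0$, and $M$
any coherent sheaf. Then, Zariski locally on $Y$,
$$M\otimes E\otimes F\simeq(M\otimes E)^{\oplus r}.$$
\end{cor}

\begin{proof}
The bundles $E\otimes F$ and $E^{\oplus r}$ are regular of the same rank.
\end{proof}

\section{Stacks over an affine scheme}
\label{affine}

Throughout this section $Y=\Spec R$, where $R$ is noetherian of finite
dimension $n$.
Two regular bundles of the same rank need not be isomorphic on all of $X$.
We first single out a class of regular bundles for which this does hold
after passing to multiples (section \ref{grothring}), and then use these
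bundles for patching (section \ref{patching}).

\subsection{The Grothendieck ring of regular bundles}
\label{grothring}

We need the splitting and cancellation theorems of Serre and Bass.

\begin{thm}[{\cite[Theorems 8.2 and 9.3]{bass}}]
\label{serrebass}
Let $\Lambda$ be a finite $R$-algebra, not necessarily commutative.
Let $P$ be a finitely generated projective $\Lambda$-module such that
$P_\mm\simeq\Lambda_\mm^{\oplus j}$ for every maximal ideal $\mm$ of $R$,
where $j>n$.
Then $\Lambda$ is a direct summand of $P$.
Moreover, if $P\oplus Q\simeq P'\oplus Q$ with $Q$ finitely generated
projective, then $P\simeq P'$.
\end{thm}

\begin{defn}
Suppose $X$ is nonempty and has a regular bundle.
We let $\cR(X)$ be the Grothendieck group of the semigroup of regular
bundles under direct sum, tensored with $\Q$.
Tensor product makes $\cR(X)$ a commutative $\Q$-algebra, for which we do
not claim a unit, and rank defines a surjective homomorphism
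$\cR(X)\to\Q$.
\end{defn}

\begin{lm}
\label{ringfacts}
\begin{romanlist}
\item If regular bundles $E$ and $F$ have the same class in $\cR(X)$, then
$E^{\oplus m}\simeq F^{\oplus m}$ for some $m>0$.
\item Every element of positive rank in $\cR(X)$ has a positive multiple
which is the class of a regular bundle.
\item Every element of rank zero in $\cR(X)$ is nilpotent.
\end{romanlist}
\end{lm}

\begin{proof}
In (i), we have $E^{\oplus m}\oplus Q\simeq F^{\oplus m}\oplus Q$ for some
regular $Q$ and some $m$, which we may take greater than $n$.
Apply Proposition \ref{localprop} (ii) and cancellation over $\End(E)$.

In (ii), we may assume the element is $[E]-[F]$, with $E$ and $F$ regular
of ranks $e>f$.
Suppose $E'$ is regular of rank $jf$, with $j>n+1$.
It is locally isomorphic to $F^{\oplus j}$ by
Proposition \ref{localprop} (iv).
Theorem \ref{serrebass}, applied over $\End(F)$, gives
$E'\simeq F\oplus E''$, and $E''$ is regular of rank $(j-1)f$ by
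Lemma \ref{ops} (ii).
Start with $E'=E^{\oplus f(n+1)}$, for which $j=e(n+1)$, and split off $F$
a total of $f(n+1)$ times.
What remains is a regular bundle of class $f(n+1)([E]-[F])$.

In (iii), we may assume the element is $\xi=[F]-[E]$, with $E$ and $F$
regular of the same rank.
Cover $Y$ by principal open sets $U_1$, $\ldots$, $U_s$ over which $E$ and
$F$ are isomorphic.
Clearing denominators, we get maps $\varphi_i\colon E\to F$ on $X$ such
that $\varphi_i$ is an isomorphism over $U_i$.
Regard each $\varphi_i$ as a two-term complex.
The tensor product of these $s$ complexes is exact, since over each $U_i$
one factor is contractible.
Its nonzero terms are regular, hence projective.
So the sum of its even terms is isomorphic to the sum of its odd terms,
which says that $\xi^s=0$.
\end{proof}

\begin{pr}
\label{idempotent}
There is a unique idempotent $\varepsilon_X\in\cR(X)$ of rank one, and
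there is a regular bundle $E$ with $[E]=(\rk E)\,\varepsilon_X$.
\end{pr}

\begin{proof}
The kernel of $\cR(X)\to\Q$ is a nil ideal, and idempotents lift modulo
nil ideals.
If $\varepsilon$ and $\varepsilon'$ are two lifts of $1$, then
$\delta=\varepsilon-\varepsilon'$ is nilpotent and satisfies
$\delta^3=\delta$, so $\delta=0$.
The last assertion follows from Lemma \ref{ringfacts} (ii).
\end{proof}

\subsection{Patching}
\label{patching}

\begin{lm}
\label{zariski}
If $X$ has regular bundles Zariski locally on $Y$, then $X$ has a regular
bundle.
\end{lm}

\begin{proof}
First let $Y=U\cup V$, with $U$ and $V$ affine open, and suppose that $X_U$
and $X_V$ have regular bundles.
If $X_{U\cap V}$ is empty, we need only make the ranks equal.
Otherwise, Proposition \ref{idempotent} provides regular bundles $E$ on
$X_U$ and $F$ on $X_V$, which we may take of the same rank $r$, with
classes $r\varepsilon_{X_U}$ and $r\varepsilon_{X_V}$.
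Restriction is a ring homomorphism preserving rank.
By uniqueness of the idempotent over the affine scheme $U\cap V$, the
restrictions of $E$ and $F$ have the same class in $\cR(X_{U\cap V})$.
So $E^{\oplus m}$ and $F^{\oplus m}$ are isomorphic over $U\cap V$ for some
$m>0$, by Lemma \ref{ringfacts} (i), and they glue to a regular bundle.

In general, let $J$ be the set of $f\in R$ such that $X_{D(f)}$ has a
regular bundle. It is stable under multiplication by $R$.
It is stable under addition by the case just treated, because $D(f+g)$ is
the union of $D(f(f+g))$ and $D(g(f+g))$.
So $J$ is an ideal, and by hypothesis it lies in no maximal ideal.
\end{proof}

\begin{pr}
\label{affinecase}
The stack $X$ has a regular bundle.
\end{pr}

\begin{proof}
By Lemma \ref{localcover} and the local structure of \'etale morphisms,
there are finitely many standard \'etale $Y$-schemes
$$U_i=\Spec\,(R[t]/(f_i))_{g_i},\qquad f_i\text{ monic of positive degree},$$
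whose images cover $Y$ and such that each $X_{U_i}$ has a finite flat
cover.
Adjoining roots one at a time, we obtain a finite free $R$-algebra $R'$ of
positive rank over which every $f_i$ is a product of linear factors.
Put $Y'=\Spec R'$.

Suppose $y'\in Y'$ lies over the image of $U_i$.
Then one of the roots $\alpha\in R'$ of $f_i$ has $g_i(\alpha)$ invertible
at $y'$, and $\alpha$ defines a $Y$-morphism from a neighborhood of $y'$ to
$U_i$.
Thus $X_{Y'}$ has finite flat covers, and hence regular bundles, Zariski
locally on $Y'$.
By Lemma \ref{zariski} it has a regular bundle, which we push forward to
$X$ using Lemma \ref{ops} (iv).
\end{proof}

\section{Stacks over a quasiprojective scheme}
\label{qproj}

Throughout this section $Y$ is of finite type over $\Z$, of dimension $n$,
and $L$ is an ample invertible sheaf on $Y$.
We write $L$ also for its pullbacks.
After a lemma on general position (section \ref{genpos}), we construct a
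regular bundle (section \ref{enlarge}) and then a finite flat cover
(section \ref{covers}).

\subsection{General position over the integers}
\label{genpos}

As in \cite{dj}, we make general choices after passing to a ring of
algebraic integers.
We use Skolem's theorem: if the coefficients of
$h\in\Z[a_1,\ldots,a_M]$ have greatest common divisor $1$, then $h$ takes
a unit value at some tuple of algebraic integers
(see \cite{dade}; this is also a special case of \cite{rum}).

\begin{lm}
\label{avoid}
Let $B\subset\A^M_Y$ be constructible, and let $T$ be a finite set of
closed points of $Y$.
Suppose that the fiber $B_y\subset\A^M_{k(y)}$ has codimension greater than
$n$ for $y\notin T$, and positive codimension for $y\in T$.
Then there are a ring of integers $\oo$ in a number field and a point
$a\in\oo^M$ such that the image of the induced morphism
$Y\otimes_\Z\oo\to\A^M_Y$ is disjoint from $B$.
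\end{lm}

\begin{proof}
Let $C$ be the image of $B$ in $\A^M_\Z$. It is constructible.
The fibers of $Y\to\Spec\Z$ have dimension at most $n$, and the points of
$T$ have finite residue fields.
So every fiber of $B\to\Spec\Z$ has dimension less than $M$.
Hence $C$ contains none of the prime ideals $(0)$ and $(p)$ of
$\Z[a_1,\ldots,a_M]$.

Let $\pp$ be a generic point of the closure of $C$; it belongs to $C$.
Choose an element of $\pp$ outside the ideal generated by $\pp\cap\Z$.
Its content is not in $\pp$, so its primitive part is in $\pp$.
The product $h$ of these primitive polynomials, one for each $\pp$, is
primitive and vanishes on $C$.
Take $a$ such that $h(a)$ is a unit.
\end{proof}

\begin{lm}
\label{surjcodim}
Let $\Lambda$ be a finite-dimensional algebra over an algebraically closed
field $K$, and let $u\ge v$.
The maps which are not surjective form a closed subset of codimension at
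least $u-v+1$ in $\Hom_\Lambda(\Lambda^{\oplus u},\Lambda^{\oplus v})$.
\end{lm}

\begin{proof}
Surjectivity can be tested modulo the radical of $\Lambda$, hence on each
simple quotient $M_d(K)$.
There it says that a $dv\times du$ matrix has maximal rank, and this fails
in codimension $d(u-v)+1$.
\end{proof}

\subsection{Enlarging the regular locus}
\label{enlarge}

\begin{pr}
\label{globalbundle}
The stack $X$ has a regular bundle.
\end{pr}

\begin{proof}
We prove the following statement by descending induction on $d$.
\begin{itemize}
\item[$(H_d)$] For every finite set $T$ of closed points of $Y$, there are
a closed subset $S\subset Y\setminus T$ of $Y$ with $\dim S\le d$, and a
coherent sheaf on $X$ whose restriction to $X_{Y\setminus S}$ is a regular
bundle.
\end{itemize}
The proposition is $(H_{-1})$.
Since $L$ is ample, $T$ lies in an affine open subset $U$.
The stack $X_U$ has a regular bundle by Proposition \ref{affinecase}, and
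this extends to a coherent sheaf on $X$ \cite[Corollaire 15.5]{lmb}.
So $(H_n)$ holds.

Assume $(H_d)$ with $d\ge0$, and fix $T$.
Choose pairs $(S_1,F_1)$, $\ldots$, $(S_4,F_4)$ as in $(H_d)$, one after
another.
When choosing the $j$th pair, add to $T$ a closed point from each
irreducible component of each earlier $S_i$.
Then $\dim(S_i\cap S_j)<d$ for $i\ne j$.
Put $S=S_1\cup\cdots\cup S_4$.
Replacing each $F_i$ by a direct sum of at least $n+1$ copies of itself, we
may assume that all four have the same rank $r$ on their respective open
sets, and that $r/|G_x|>n$ for all geometric points $x$ over
$Y\setminus S$.
On each $d$-dimensional irreducible component of each $S_i$, choose a
closed point which lies on no other $S_j$. Let $T'$ be the set of these
points.

Define
$$D'=(F_1\otimes F_2)^{\oplus r^2},\qquad
D''=(F_3\otimes F_4)^{\oplus r^2},\qquad
H=F_1\otimes F_2\otimes F_3\otimes F_4,$$
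and let $D=D'\oplus D''$.
Over $Y\setminus S$, the sheaves $D'$, $D''$ and $H$ are regular bundles of
rank $r^4$.
Suppose $t\in T'$ lies on $S_1$ or $S_2$.
Near $t$, the sheaves $F_3$ and $F_4$ and one of $F_1$, $F_2$ are regular
bundles. By Corollary \ref{absorb},
\begin{equation}
\label{neart}
H\simeq D'\quad\text{and}\quad D''\text{ is regular of rank }r^4
\quad\text{over a neighborhood of }t.
\end{equation}
If $t$ lies on $S_3$ or $S_4$, the same holds with $D'$ and $D''$
exchanged, and we make this exchange tacitly below.

Choose $N$ such that the coherent sheaf $\pi_*\sHom(D,H)\otimes L^N$ is
generated by global sections $\psi_1$, $\ldots$, $\psi_M$, and consider the
family of maps
$$\psi_a=\sum a_i\psi_i\colon D\to H\otimes L^N$$
parametrized by $\A^M_Y$. We impose two conditions on $a$.

The first is surjectivity over $Y\setminus S$.
Let $B_0\subset\A^M_{Y\setminus S}$ be the image of the support of the
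cokernel of the universal map. It is closed, since $\pi$ is proper.
Let $x\colon\Spec K\to X$ be a geometric point over $Y\setminus S$.
Proposition \ref{localprop} (iii), applied to the regular bundle
$\sHom(D,H\otimes L^N)$ on $X_{Y\setminus S}$, shows that the linear map
$$K^M\to\Hom_{G_x}(x^*D,x^*(H\otimes L^N)),\qquad a\mapsto x^*\psi_a,$$
is surjective.
The two representations are free, of ranks $2r^4/|G_x|$ and $r^4/|G_x|$.
By Lemma \ref{surjcodim}, the set of $a$ for which $x^*\psi_a$ is not
surjective has codimension greater than $n$.
A geometric fiber of $\pi$ has finitely many points, so the fibers of $B_0$
have codimension greater than $n$.

The second condition concerns a point $t\in T'$.
Using (\ref{neart}), identify $H\otimes L^N$ with $D'$ near $t$.
Let $\Lambda_t$ be the stalk of $\pi_*\sEnd(D')$ at $t$, a finite
$\cO_{Y,t}$-algebra.
As $D'$ is a direct summand of $D$, the linear map
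$$k(t)^M\to\Lambda_t\otimes k(t),\qquad a\mapsto\psi_a|_{D'},$$
is surjective.
The determinant of left multiplication by $\psi_a|_{D'}$ on
$\Lambda_t\otimes k(t)$ is therefore a nonzero polynomial in $a$.
Let $B_t\subset\A^M_{k(t)}$ be its zero locus.

Apply Lemma \ref{avoid} to $B_0\cup\bigcup_{t\in T'}B_t$.
We obtain $Y'=Y\otimes_\Z\oo$ and a map
$\psi=\psi_a\colon D\to H\otimes L^N$ on $X_{Y'}$.
Let $F'=\ker\psi$.
Over the preimage of $Y\setminus S$ the map $\psi$ is surjective, so $F'$
is regular of rank $r^4$ there, by Lemma \ref{ops} (ii).
Let $t'\in Y'$ lie over $t\in T'$.
By flat base change, the germ of $\psi|_{D'}$ at $t'$ is an element of
$\Lambda_t\otimes\cO_{Y',t'}$.
It is invertible modulo the maximal ideal of $\cO_{Y',t'}$, hence
invertible.
So $\psi|_{D'}$ is an isomorphism over a neighborhood of $t'$.
Over that neighborhood the projection $F'\to D''$ is an isomorphism, and
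by (\ref{neart}) the sheaf $F'$ is regular of rank $r^4$ near $t'$.

Thus $F'$ is a regular bundle away from a closed subset $S'\subset Y'$
whose image in $Y$ is contained in $S\setminus T'$.
This image is closed and contains no $d$-dimensional component of $S$, so
it has dimension less than $d$. It is disjoint from $T$.
Over its complement, the pushforward of $F'$ to $X$ is regular by
Lemma \ref{ops} (iv). This proves $(H_{d-1})$.
\end{proof}

\subsection{Finite flat covers}
\label{covers}

We now slice a projective bundle, as Kresch and Vistoli \cite{kv} do for
Deligne-Mumford stacks over a field.
Let $E$ be the direct sum of $n+2$ copies of a regular bundle, and let
$r=\rk E$.
Let $P\to X$ be the bundle of lines in $E$, and let $\rho\colon P\to Y$ be
the projection.

\begin{lm}
\label{bpf}
For some $d>0$, the map $\rho^*\rho_*\cO_P(d)\to\cO_P(d)$ is surjective.
\end{lm}

\begin{proof}
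Fix $y\in Y$ and take $\cO_{Y,y}\to A$ as in the proof of
Proposition \ref{localprop}.
Let $Z\to X_A$ be a finite flat cover, of degree $m$.
A closed point $w$ of $P_A$ has finitely many preimages in $P\times_XZ$.
Since $Z$ is affine, $\cO(1)$ is globally generated on $P\times_XZ$.
Since the residue field of $A$ is infinite, some section vanishes at none
of these preimages.
Its norm is a section of $\cO(m)$ on $P_A$ which does not vanish at $w$.
So the map in the statement, with $d=m$, is surjective along the fiber over
$y$.
As $\rho$ is proper, it is surjective over a neighborhood of $y$, and the
same is then true for every multiple of $m$.
Finitely many such neighborhoods cover $Y$.
\end{proof}

\begin{lm}
\label{freelocus}
Let $x\colon\Spec K\to X$ be a geometric point, and let $P_x$ be the
projective space of lines in $x^*E$.
The points of $P_x$ with nontrivial stabilizer in $G_x$ form a subset of
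codimension greater than $n$.
\end{lm}

\begin{proof}
Write $x^*E=(KG_x)^{\oplus u}$, where $u>n$.
Suppose one of the components of $v=(v_1,\ldots,v_u)$ is a unit of $KG_x$.
Then $v$ has zero annihilator.
If a subgroup scheme $G'$ preserves the line $Kv$, then $KG'\cdot v=Kv$,
and so $|G'|=1$.
The non-units form a proper closed cone in $KG_x$, so the remaining vectors
form a cone of codimension at least $u$.
\end{proof}

\begin{pr}
\label{coverprop}
The stack $X$ has a finite flat cover which is a local complete
intersection morphism.
\end{pr}

\begin{proof}
Take $d$ as in Lemma \ref{bpf}, and put
$\cS=\rho_*\cO_P(d)=\pi_*\Sym^dE^\vee$.
We get a morphism $P\to\Proj\Sym\cS$ under which $\cO(1)$ pulls back to
$\cO_P(d)$.
For each geometric point $x\colon\Spec K\to X$, the induced morphism
$$f_x\colon P_x\to\Proj\Sym(\cS\otimes K)$$
is therefore finite.
Let $e=n+1$, and choose $N$ and finitely many global sections which
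generate $\Sym^e\cS\otimes L^N$.
Let $\A^M_Y$ parametrize the $(r-1)$-tuples $(s_1,\ldots,s_{r-1})$ of linear
combinations of these sections.
Each $s_i$ gives a section of $\cO_P(de)\otimes L^N$.
Let $\mathcal Z\subset P\times_Y\A^M_Y$ be their common zero locus.

The points of $\mathcal Z$ which have nontrivial stabilizer, or at which
$\mathcal Z\to X\times_Y\A^M_Y$ is not quasi-finite, form a closed subset.
Let $B\subset\A^M_Y$ be its image, which is closed.
We claim that the fibers of $B$ have codimension greater than $n$.
It suffices to consider one geometric point $x$ at a time.
The space $K^M$ maps linearly onto the space of $(r-1)$-tuples of forms of
degree $e$ on the target of $f_x$, so we may count conditions there.

A given point of $P_x$ imposes $r-1$ independent conditions on a tuple, and
$\dim P_x=r-1$.
By Lemma \ref{freelocus}, the tuples having a common zero with nontrivial
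stabilizer form a set of codimension greater than $n$.
Next, if the common zero locus in $P_x$ has positive dimension, then some
$s_i$ vanishes on an irreducible component of the zero locus of
$s_1$, $\ldots$, $s_{i-1}$.
Such a component has positive dimension, and so does its image under
$f_x$.
Any $e+1$ distinct points of a projective space impose independent
conditions on forms of degree $e$.
So, for fixed $s_1$, $\ldots$, $s_{i-1}$, the form $s_i$ is confined to a
finite union of subspaces of codimension at least $e+1$.
This proves the claim.

Lemma \ref{avoid} now gives $Y'=Y\otimes_\Z\oo$ and a closed substack
$Z\subset P_{Y'}$ which has trivial stabilizers, is quasi-finite over
$X_{Y'}$, and is cut out by $r-1$ equations in a projective bundle of
relative dimension $r-1$.
Hence $Z\to X_{Y'}$ is a finite flat local complete intersection morphism,
of degree $(de)^{r-1}$.
Having trivial stabilizers, $Z$ is an algebraic space.
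It is proper and quasi-finite over $Y$, so it is a scheme, finite over $Y$.
Finally, $X_{Y'}\to X$ is a base change of $\Spec\oo\to\Spec\Z$, which is
also a finite flat local complete intersection morphism.
\end{proof}

\section{The main theorem and its consequences}
\label{general}

\subsection{Passage to a general base}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By noetherian approximation (\cite[Appendix C]{tt} for $Y$ and $L$, and
\cite[Appendix B]{rydh} for $X$), we can write $X=X_0\times_{Y_0}Y$.
Here $Y_0$ is of finite type over $\Z$ and has an ample invertible sheaf,
and $X_0\to Y_0$ is separated and quasi-finite.
Let $Y_1$ be the coarse space of $X_0$ (Remark \ref{keelmori}).
It is separated and quasi-finite over $Y_0$.
By Zariski's main theorem it is a scheme, quasi-affine over $Y_0$, so it
has an ample invertible sheaf.
Proposition \ref{coverprop} applies to the proper quasi-finite morphism
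$X_0\to Y_1$ and gives a cover $Z_0\to X_0$ with $Z_0$ finite over $Y_1$.
Then $Z=Z_0\times_{Y_0}Y$ satisfies (i).

Part (ii) is Lemma \ref{ops} (iii).

For (iii), let $M$ be quasi-coherent on $X$.
The map $\cO_X\to E=q_*\cO_Z$ is locally split, so evaluation at $1$ is a
surjection $\sHom(E,M)\to M$.
Its source is a $q_*\cO_Z$-module, hence equals $q_*M'$ for a
quasi-coherent sheaf $M'$ on $Z$.
The pullback of $L$ to $Z$ is ample, so $M'$ is a quotient of a direct sum
of its negative powers. Applying the exact functor $q_*$ gives (iii).

A quasi-compact and quasi-separated algebraic stack with affine stabilizers
has the resolution property if and only if it is the quotient of a
quasi-affine scheme by some $GL_N$.
This is the theorem of Totaro \cite{tot} and Gross \cite{gro}, and it
gives (iv).
\end{proof}

\begin{rem}
When $X$ is a $\mu_m$-gerbe over $Y$, the weight one part of a regular
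bundle is a twisted vector bundle of positive rank.
So Theorem \ref{mainthm} contains Gabber's theorem.
Some hypothesis on $Y$ is needed, and finite stabilizers cannot be replaced
by affine ones: a $\mu_2$-gerbe over a nonseparated surface can fail to be
a quotient stack, and so can a ${\mathbb G}_m$-gerbe over a normal affine
surface \cite{ehkv}.
\end{rem}

\subsection{Generating sheaves and projective stacks}

\begin{cor}
\label{coarsecor}
Let $X$ be an algebraic stack of finite type and with finite diagonal over
a noetherian ring, and let $\pi\colon X\to Y$ be its coarse space.
\begin{romanlist}
\item If $Y$ is a scheme, then $X$ has a Zariski covering by quotient
stacks, each of which has a finite flat cover by an affine scheme.
\item If $Y$ is quasiprojective, then $X$ is a quotient stack, and there is
a vector bundle $E$ on $X$ such that
$$\pi^*\pi_*\sHom(E,M)\otimes E\to M$$
is surjective for every quasi-coherent $M$.
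The functor $\pi_*\sHom(E,-)$ identifies $\QCoh(X)$ with the category of
quasi-coherent right modules over the coherent $\cO_Y$-algebra
$\pi_*\sEnd(E)$.
\end{romanlist}
\end{cor}

\begin{proof}
For (i), apply Theorem \ref{mainthm} over the affine open subsets of $Y$.
For (ii), apply it over $Y$, take $E$ regular, and use
Proposition \ref{localprop} (ii) over each affine open subset.
\end{proof}

For a tame Deligne-Mumford stack, the bundle in (ii) is a generating sheaf
in the sense of Olsson and Starr \cite{os}.
Their results on stacks with quasiprojective coarse space thus hold without
the assumption that the stack is a global quotient.

\begin{cor}
Let $X$ be a separated Deligne-Mumford stack of finite type over a field of
characteristic zero.
Then $X$ has quasiprojective coarse space if and only if it admits a
locally closed embedding in a smooth proper Deligne-Mumford stack with
projective coarse space.
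\end{cor}

\begin{proof}
By \cite[Theorem 5.3]{kgeom}, such an embedding exists if and only if $X$
is a quotient stack and has quasiprojective coarse space.
By Corollary \ref{coarsecor}, the second condition implies the first.
\end{proof}

In the terminology of \cite{kgeom}, a separated Deligne-Mumford stack in
characteristic zero is therefore projective, or quasiprojective, exactly
when its coarse space is.

\begin{thebibliography}{99}

\bibitem{bass} H. Bass, $K$-theory and stable algebra,
{\em Publ. Math. IH\'ES} {\bf 22} (1964), 5--60.

\bibitem{bhm} D. Bragg, J. Hall, and S. Mathur, Unipotent morphisms,
preprint, 2021.

\bibitem{con} B. Conrad, The Keel-Mori theorem via stacks, preprint, 2005.

\bibitem{dade} E. C. Dade, Algebraic integral representations by arbitrary
forms, {\em Mathematika} {\bf 10} (1963), 96--100.

\bibitem{ehkv} D. Edidin, B. Hassett, A. Kresch, and A. Vistoli,
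Brauer groups and quotient stacks, {\em Amer. J. Math.} {\bf 123} (2001),
761--777.

\bibitem{gab} O. Gabber, Some theorems on Azumaya algebras, in
{\em The Brauer group}, Lecture Notes in Math. 844, Springer, 1981,
129--209.

\bibitem{gro} P. Gross, Tensor generators on schemes and stacks,
{\em Algebr. Geom.} {\bf 4} (2017), 501--522.

\bibitem{ega} A. Grothendieck, \'El\'ements de g\'eom\'etrie
alg\'ebrique III, premi\`ere partie, {\em Publ. Math. IH\'ES} {\bf 11}
(1961).

\bibitem{hoo} R. Hoobler, When is ${\rm Br}(X)={\rm Br}'(X)$?, in
{\em Brauer groups in ring theory and algebraic geometry},
Lecture Notes in Math. 917, Springer, 1982, 231--244.

\bibitem{jan} J. C. Jantzen, {\em Representations of algebraic groups},
2nd ed., Amer. Math. Soc., 2003.

\bibitem{dj} A. J. de Jong, A result of Gabber, preprint.

\bibitem{km} S. Keel and S. Mori, Quotients by groupoids,
{\em Ann. of Math.} {\bf 145} (1997), 193--213.

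\bibitem{kcycle} A. Kresch, Cycle groups for Artin stacks,
{\em Invent. Math.} {\bf 138} (1999), 495--536.

\bibitem{kgeom} A. Kresch, On the geometry of Deligne-Mumford stacks, in
{\em Algebraic geometry, Seattle 2005}, Proc. Sympos. Pure Math. 80,
Part 1, Amer. Math. Soc., 2009, 259--271.

\bibitem{kv} A. Kresch and A. Vistoli, On coverings of Deligne-Mumford
stacks and surjectivity of the Brauer map,
{\em Bull. London Math. Soc.} {\bf 36} (2004), 188--192.

\bibitem{lmb} G. Laumon and L. Moret-Bailly, {\em Champs alg\'ebriques},
Springer, 2000.

\bibitem{lo} W. L\"uck and B. Oliver, The completion theorem in $K$-theory
for proper actions of a discrete group, {\em Topology} {\bf 40} (2001),
585--616.

\bibitem{mat} S. Mathur, The resolution property via Azumaya algebras,
{\em J. Reine Angew. Math.} {\bf 774} (2021), 93--126.

\bibitem{os} M. Olsson and J. Starr, Quot functors for Deligne-Mumford
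stacks, {\em Comm. Algebra} {\bf 31} (2003), 4069--4096.

\bibitem{par} J. Pardon, Enough vector bundles on orbispaces,
{\em Compos. Math.} {\bf 158} (2022), 2046--2081.

\bibitem{rum} R. Rumely, Arithmetic over the ring of all algebraic
integers, {\em J. Reine Angew. Math.} {\bf 368} (1986), 127--133.

\bibitem{rydh} D. Rydh, Noetherian approximation of algebraic spaces and
stacks, {\em J. Algebra} {\bf 422} (2015), 105--147.

\bibitem{sp} The Stacks project authors, {\em The Stacks project}.

\bibitem{tt} R. W. Thomason and T. Trobaugh, Higher algebraic $K$-theory of
schemes and of derived categories, in {\em The Grothendieck Festschrift},
vol. III, Birkh\"auser, 1990, 247--435.

\bibitem{tot} B. Totaro, The resolution property for schemes and stacks,
{\em J. Reine Angew. Math.} {\bf 577} (2004), 1--22.

\end{thebibliography}
\end{document}
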